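\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3.2cm,vmargin=3.5cm]{geometry}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand\B{\mathbb{B}}
\newcommand\C{\mathbb{C}}
\newcommand\D{\mathbb{D}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Cc{\mathcal{C}}
\newcommand\Oc{\mathcal{O}}
\newcommand\Aut{\mathrm{Aut}}
\newcommand\SU{\mathrm{SU}}
\newcommand\lk{\mathrm{lk}}
\newcommand\dist{\mathrm{dist}}

\begin{document}

\begin{center}
{\bf\LARGE Knotted complex lines in $\C^2$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{0.7cm}

\begin{quote}
{\small
\noindent{\bf Abstract}\hspace*{0.1cm}
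We construct topologically knotted proper holomorphic embeddings $\C\to\C^2$, thereby answering a question from Kirby's problem list. The fundamental group of the complement can be made to contain a nonabelian free group and to be infinitely generated. We also show that uncountably many different groups occur. The same follows for embeddings $\C^{n-1}\to\C^n$ for every $n\ge2$.

\vspace*{0.2cm}
\noindent{\bf Keywords}\hspace*{0.1cm} proper holomorphic embedding, knotted surface, holomorphic automorphism

\vspace*{0.1cm}
\noindent{\bf MSC (2020):}\hspace*{0.1cm} 32H02; 32E30, 32M17, 57K45}
\end{quote}

\section{Introduction}

By a {\em line} in $\C^2$ we mean the image of a proper holomorphic embedding $f\colon\C\to\C^2$. The embedding is {\em straightenable} if $f=\Phi(\cdot,0)$ for a holomorphic automorphism $\Phi$ of $\C^2$. It is {\em knotted} if no homeomorphism of $\C^2$ carries $f(\C)$ onto $\C\times\{0\}$. The {\em group} of a line $L$ is $\pi_1(\C^2\setminus L)$. It is normally generated by a {\em meridian}, that is, by the positively oriented boundary of a small holomorphic disc transverse to $L$. An unknotted line has group $\Z$.

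The theorem of Abhyankar and Moh \cite{AM} and Suzuki \cite{Suzuki} says that every polynomial embedding $\C\to\C^2$ is straightenable. For transcendental embeddings this fails, as was shown by Forstneri\v c, Globevnik, and Rosay \cite{FGR}; by Buzzard and Forn\ae ss \cite{BF}, the complement of a line can even be Kobayashi hyperbolic. The obstructions found in these papers are analytic. Problem 4.102 in Kirby's list \cite{Kirby} asks whether there is also a topological one: can a proper holomorphic embedding of $\C$, or of the unit disc, into $\C^2$ be knotted? Baader, Kutzschebauch, and Wold \cite{BKW} gave a positive answer for the disc, using a Fatou--Bieberbach domain of Globevnik \cite{Globevnik} to cut a knotted disc out of a larger curve. (See also Hayden \cite{Hayden} for exotically knotted complex curves.) That construction produces a curve of hyperbolic type, and to the best of our knowledge the question for $\C$ has remained open. We settle it by means of the following theorem.

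\begin{theorem}\label{th:main}
Let $G$ be a compact connected Lie group with simple Lie algebra, let $\mu\in G$ be a noncentral element, and let $\Gamma\subset G$ be a countable subgroup. Every straightenable embedding $\C\to\C^2$ can be approximated uniformly on compacts by proper holomorphic embeddings $f\colon\C\to\C^2$ for which there is a homomorphism
\[
\rho\colon\pi_1(\C^2\setminus f(\C))\to G
\]
that maps meridians to conjugates of $\mu$ and whose image contains $\Gamma$.
\end{theorem}

The case $G=\SU(2)$ yields the answer to Kirby's problem.

\begin{corollary}\label{cor:main}
There is a knotted proper holomorphic embedding $\C\to\C^2$. It can be chosen so that its group contains a free group of rank two and is not finitely generated.
\end{corollary}

The proof of Theorem \ref{th:main} builds on the method by which Alarc\'on and Forstneri\v c \cite{AF} constructed complete densely embedded lines, and which goes back in part to \cite{AGL,FGR}. One forms a limit of straightenable embeddings. At each step a compact piece is left almost unchanged, while the Anders\'en--Lempert theory \cite{AL,FR} is used to push the curve off an obstacle and to drag a remote part of it to a prescribed position. In \cite{AF} the obstacle is a labyrinth and the prescribed position is a point. Here we push a large ball off a system of real curves, by a lemma of Wold \cite{Wold}, and we drag remote parts of a line along prescribed discs, as in \cite{BF}. (We refer to \cite{F,FK} for accounts of these techniques.)

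Every line in our sequence is unknotted, but its complement in a large ball has a nonabelian representation in $G$. The difficulty is to keep this representation when the ball grows and the pieces of the line inside it join up. We arrange that all loops created by the joining are linked by a second, disjoint line. A theorem of Gerstenhaber and Rothaus \cite{GR} on equations over compact groups then extends the representation to the complement of both lines. This use of \cite{GR} is borrowed from Gordon's work on ribbon concordance \cite{Gordon}; see also \cite{DLVW}. There is no control on the monodromy around the second line, or on where else that line enters the ball. Both defects disappear when it is replaced by many parallel copies, since every element of $G$ is a product of a fixed number of conjugates of $\mu$. Finally, all these parallel lines are merged into one.

A refinement of the construction shows that there are many knot types.

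\begin{theorem}\label{th:many}
There are uncountably many lines in $\C^2$ with pairwise nonisomorphic groups.
\end{theorem}

\begin{corollary}\label{cor:many}
For every $n\ge2$ there are uncountably many proper holomorphic embeddings $\C^{n-1}\to\C^n$ whose images have pairwise nonhomeomorphic complements.
\end{corollary}

Our method does not compute the groups, and it leaves the following question open.

\begin{problem}
Is there a knotted line in $\C^2$ whose group is finitely generated?
\end{problem}

\subsection*{Notation}
We write $\D$ for the open unit disc in $\C$ and $\B$ for the open unit ball in $\C^2$. A map on a compact set is called holomorphic, or an embedding, if it is so on a neighborhood of that set. Homology has rational coefficients. If $A$ is a closed complex curve in a domain $W$ diffeomorphic to $\R^4$ and $\sigma$ is a $1$-cycle in $W\setminus A$, then $\lk(\sigma,A)$ is the intersection number of $A$ with a $2$-chain in $W$ bounded by $\sigma$. A {\em flat $G$-bundle} is a principal bundle for the group $G$ with the discrete topology. On a connected manifold, a flat bundle with a chosen frame at the base point is the same thing as its holonomy representation.

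\section{Proof of Theorem \ref{th:main} and Corollary \ref{cor:main}}\label{sec:proof}

Let $\Cc$ be the conjugacy class of $\mu$. We use the well known fact that there is an $N_0$ such that
\begin{equation}\label{eq:N}
\text{for every $N\ge N_0$, each element of $G$ is a product of $N$ elements of $\Cc$.}
\end{equation}
(By simplicity some power of $\Cc$ has an interior point, which may be taken of finite order. A higher power is then a neighborhood of $1$, and a still higher one equals $G$.) For $G=\SU(2)$ and $\mu$ of trace zero one can take $N_0=2$. A representation or a flat bundle on the complement of a smooth complex curve is called {\em admissible} if its holonomy along every meridian lies in $\Cc$.

Write $\Gamma=\{\gamma_1,\gamma_2,\ldots\}$. Let $f_0$ be a straightenable embedding, and fix a base point $p\in\B\setminus f_0(\C)$. Put $R_{-1}=0$ and $R_0=1$. We are going to find, for $i=0,1,2,\ldots$,
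\begin{itemize}
\item[(a)] straightenable embeddings $f_i\colon\C\to\C^2$, with images $L_i=f_i(\C)$,
\item[(b)] numbers $R_i\ge R_{i-1}+1$ and admissible representations $\rho_i\colon\pi_1(R_i\B\setminus L_i,p)\to G$,
\item[(c)] closed balls $B_i$ centered at $0$ with $R_{i-1}\B\subset B_i\subset R_i\B$, and connected open sets $O_i\ni p$ with $\overline O_i\subset\mathring B_i\setminus L_i$,
\item[(d)] numbers $r_i>0$ and $0<\epsilon_i<1$ such that $f_i(\zeta)\notin B_i$ for $|\zeta|\ge r_i$ and
\[
2\epsilon_i<\dist\big(O_i,\;L_i\cup(\C^2\setminus B_i)\big),
\]
\end{itemize}
which for $i\ge1$ are related as follows:
\begin{itemize}
\item[(i)] $|f_i-f_{i-1}|<\epsilon_{i-1}$ on $r_{i-1}\overline\D$,
\item[(ii)] $f_i(\zeta)\notin B_{i-1}$ for $|\zeta|\ge r_{i-1}$,
\item[(iii)] $\overline O_{i-1}\subset O_i$, and $\rho_i$ agrees with $\rho_{i-1}$ on loops in $O_{i-1}$,
\item[(iv)] $O_i$ contains all points of $R_{i-1}\overline\B$ at distance at least $1/i$ from $L_i$, and it contains a loop which $\rho_i$ maps to $\gamma_i$,
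\item[(v)] $r_i>r_{i-1}+1$, $\epsilon_i<\epsilon_{i-1}/2$, and every holomorphic map within $2\epsilon_i$ of $f_i$ on $r_i\overline\D$ is an injective immersion on $r_{i-1}\overline\D$.
\end{itemize}
For $i=0$ we take $\rho_0(\sigma)=\mu^{\lk(\sigma,L_0)}$ and let $O_0$ be a small ball around $p$. The number $r_0$ may be as large, and $\epsilon_0$ as small, as we wish.

Let us first see why this proves the theorem. By (i) and (v), the maps $f_i$ converge to an injective holomorphic immersion $f\colon\C\to\C^2$ with $|f-f_i|<2\epsilon_i$ on $r_i\overline\D$. If $r_k\le|\zeta|\le r_{k+1}$, then by (ii) the points $f(\zeta)$ and $f_j(\zeta)$, $j>k$, lie within $2\epsilon_{k+1}$ of a point outside $B_k$. Together with (ii) for $|\zeta|\ge r_{j-1}$, this shows that $f$ is proper and that the maps $f_j$ are proper uniformly in $j$. In view of (d), it also shows that the line $L_\infty=f(\C)$ misses every $O_i$.

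Uniform properness gives $\dist(x,L_i)\to\dist(x,L_\infty)$ for each $x\in\C^2$. Hence, by (iv), the increasing union of the sets $O_i$ equals $\C^2\setminus L_\infty$. By (iii), the $\rho_i$ define a homomorphism $\rho\colon\pi_1(\C^2\setminus L_\infty,p)\to G$, and by (iv) its image contains $\Gamma$. A small disc which meets $L_\infty$ once and transversely meets $L_i$ in the same way for large $i$. Therefore $\rho$ is admissible, as required.

The induction rests on three lemmas. The first is due to Wold \cite[Lemma 1]{Wold}; see also \cite[Lemma 2.2]{KLW}.

\begin{lemma}\label{lem:wold}
Let $K\subset\C^2$ be a compact polynomially convex set. Let $\Lambda\subset\C^2\setminus K$ be a union of finitely many disjoint smooth real curves, each a properly embedded copy of $\R$ or $[0,\infty)$. Assume that some complex linear function maps the ends of $\Lambda$ bijectively onto disjoint rays of the form $\{te^{\mathrm i\theta}:t\ge t_0\}$. Then for every compact set $K'\subset\C^2$ there is a $\Psi\in\Aut(\C^2)$, as close to the identity on $K$ as desired, with $\Psi(\Lambda)\cap K'=\varnothing$.
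\end{lemma}

We shall use the following consequence of the Oka--Weil theorem. If $\Omega$ is a neighborhood of a compact polynomially convex set, then there is a smaller neighborhood $\Omega'$ such that
\begin{equation}\label{eq:convex}
\text{every compact $\Oc(\Omega)$-convex subset of $\Omega'$ is polynomially convex.}
\end{equation}
Indeed, any polynomially convex compact neighborhood $\Omega'\subset\Omega$ will do.

\begin{lemma}\label{lem:move}
Let $(z,w)$ be the coordinates on $\C^2$ and $L=\{w=0\}$. Let $K\subset\C^2$ be compact and let $c>\max_K|w|$. Assume that $h_1,\ldots,h_m\colon\overline\D{}^2\to\C^2\setminus(K\cup L)$ are holomorphic embeddings with disjoint images such that $K\cup\bigcup_jh_j(\overline\D{}^2)$ is polynomially convex. Then there is an $a>0$ with the following property. There are automorphisms $\Theta$ of $\C^2$ with $\Theta(L)=L$ such that $w\circ\Theta$ is arbitrarily close to $w$ on $K$, and each $w\circ\Theta\circ h_j$ is arbitrarily close on $\overline\D{}^2$ to the function $(x,y)\mapsto c+ay$.
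\end{lemma}

\begin{proof}
The set $K$ is polynomially convex, so $\C^2\setminus(K\cup L)$ is connected. Choose paths $p_j(s)$, $0\le s\le1$, in this set from $h_j(0)$ to points of $\{w=c\}$, such that the points $p_j(s)$ are distinct for each $s$. Choose isotopies of biholomorphic germs $h_{j,s}$ at $0$ with
\[
h_{j,0}=h_j,\qquad h_{j,s}(0)=p_j(s),\qquad h_{j,1}(x,y)=p_j(1)+(x,y).
\]
Keep a neighborhood of $K$ fixed. Move the bidiscs first by $h_j(tx,ty)$, with $t$ decreasing from $1$ to $a$, and then by $h_{j,s}(ax,ay)$. If $a$ is small, the moving bidiscs are disjoint from each other and from $K\cup L$. By \eqref{eq:convex} and compactness in $s$, their union with $K$ is polynomially convex at all times. Near this union the velocity field is $w$ times a holomorphic field, so it can be approximated by polynomial fields divisible by $w$.

As observed by Varolin \cite{Varolin}, such fields are Lie combinations of complete fields tangent to $L$. Indeed, the fields $w^k\partial_z$, $zw^k\partial_z$, and $z^lw\partial_w$ are complete and tangent to $L$, and for every polynomial $A$ we have
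\begin{align*}
[z^lw\partial_w,\,zw^k\partial_z]-[z^{l+1}w\partial_w,\,w^k\partial_z]&=z^lw^{k+1}\partial_w,\\
[Aw\partial_w,\,w\partial_z]&=Aw\partial_z-A_zw^2\partial_w.
\end{align*}
The Anders\'en--Lempert theorem \cite[Theorem 2.1]{FR}, in the form given in \cite{Varolin}, now approximates the end of the isotopy by compositions of flows of these complete fields. All of them preserve $L$.
\end{proof}

The theorem of Gerstenhaber and Rothaus \cite{GR} states the following. Let $\omega_1,\ldots,\omega_n$ be words in unknowns $x_1^{\pm1},\ldots,x_n^{\pm1}$ with coefficients in a compact connected Lie group $G$. If the matrix of exponent sums is nonsingular, then the system $\omega_1=\cdots=\omega_n=1$ has a solution in $G$. We need it in the following form (cf.\ \cite{Gordon,DLVW}).

\begin{lemma}\label{lem:GR}
Let $Y$ be obtained from a CW complex $X$ by attaching at most countably many cells of dimension at most two. If $H_2(Y,X)=0$, then every flat $G$-bundle on $X$ extends to $Y$.
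\end{lemma}

\begin{proof}
Fix frames over the vertices. An extension over the new $1$-cells amounts to a choice of one element $x_j\in G$ for each of them. It extends across the $k$-th new $2$-cell if and only if a word $\omega_k$ in the $x_j^{\pm1}$, with coefficients in $G$, equals $1$. The exponent sums form the matrix of the boundary map $C_2(Y,X)\to C_1(Y,X)$. Its kernel is $H_2(Y,X)=0$, so the rows are linearly independent. For any finite set of equations we can therefore select unknowns giving a nonsingular square matrix, set the other unknowns equal to $1$, and solve by \cite{GR}. Since products of copies of $G$ are compact, the whole system has a solution.
\end{proof}

We turn to the inductive step. Suppose that the objects with index $i-1$ are given, and denote them by $f,L,\rho,B,O,r,\epsilon$. Let $E$ be the flat bundle on $R_{i-1}\B\setminus L$ determined by $\rho$. Since $f$ is straightenable, there are global holomorphic coordinates $(z,w)$ on $\C^2$ in which $f(\zeta)=(\zeta,0)$. Balls and distances will always refer to the original coordinates.

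\smallskip
\noindent{\em Step 1: Extending the bundle along the line.}
Choose closed balls $B'$, $B''$ centered at $0$ with $B\subset\mathring B'$, $B'\subset\mathring B''$, and $B''\subset R_{i-1}\B$. We may assume that $L$ is transverse to $bB''$ and that
\begin{equation}\label{eq:B'}
f(\zeta)\notin B'\quad\text{for }|\zeta|\ge r.
\end{equation}
Take $s>r$ such that $|z|^2+|w|^2<s^2$ on $B''$, and put $T=\{|z|<2s,\ |w|<\eta\}$.

The components of $L\cap\mathring B''$ are simply connected by the maximum principle. For small $\eta>0$, transversality shows that $\mathring B''\cap T$ is diffeomorphic to $(L\cap\mathring B'')\times\eta\D$, with $w$ as the second projection. Thus each component of $(\mathring B''\cap T)\setminus L$ has cyclic fundamental group, generated by a meridian. As $E$ is admissible, on each of these components it is isomorphic to the flat bundle on $T\setminus L$ with holonomy $\mu$. Gluing the two bundles, we extend $E$ from $\mathring B''\setminus L$ to an admissible bundle on $(\mathring B''\cup T)\setminus L$, still called $E$.

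Let $\beta(x)=|x|^2-b^2$, where $b$ is the radius of $B'$. For $M>0$ put
\[
\varphi=|z|^2+|w|^2e^{M\beta}-s^2,\qquad U=\{\varphi<0\},\qquad K=\{\varphi\le0\}.
\]
Then $\varphi$ is a real analytic strongly plurisubharmonic exhaustion function on $\C^2$, so $K$ is compact and polynomially convex. We have $B'\subset U$, and $U\cap L=f(s\D)$ is connected. Fix $M$ so large that $K\subset\mathring B''\cup T$. After changing $s$ slightly, we may assume that $0$ is a regular value of $\varphi$. In particular $H_1(U)=H_1(K)$ is finite dimensional.

\smallskip
\noindent{\em Step 2: Discs which link the loops of $K$.}
Every integral class in $H^1(K)$ is the winding class of a zero-free holomorphic function on $K$. By the Oka--Weil theorem there are polynomials $g_1,\ldots,g_k$ in $z,w$, without zeros on $K$, whose winding classes form a basis of $H^1(K)$. Let $Z=\{g_1\cdots g_k=0\}$. The set $\Sigma$ consisting of the singular points of $Z$ and of the points of $Z\cap L$ is finite.

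Choose a linear function $\pi$ of $z,w$ which is proper on $Z$. Each component of the normalization of $Z$ is a punctured compact Riemann surface. Hence finitely many disjoint properly embedded copies of $\R$ cut the normalization into simply connected pieces. We choose them to avoid the preimage of $\Sigma$, and such that $\pi$ maps their ends bijectively onto disjoint rays. To their images in $Z$ we add, for each point of $\Sigma$, a half-line in $\C^2\setminus K$ starting at that point. We can do so in such a way that the union $\Lambda$ of all these curves satisfies the hypotheses of Lemma \ref{lem:wold}.

Fix $c>\max_K|w|$ and an open set $O'\supset\overline O$ with $\overline{O'}\subset\mathring B\setminus L$. Take $R\ge R_{i-1}+1$ such that $K\subset(R-1)\B$ and the line $\{w=c\}$ meets $R\B$. Lemma \ref{lem:wold} gives $\Psi\in\Aut(\C^2)$ such that
\begin{itemize}
\item[(I)] $|\Psi(x)-x|<\epsilon/2$ for $x\in K$, and $\Psi^{-1}(B)\subset B'$,
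\item[(II)] for each $x\in\overline O$, the segment from $x$ to $\Psi^{-1}(x)$ lies in $O'$,
\item[(III)] the domain $W^+=\Psi^{-1}((R+2)\B)$ does not meet $\Lambda$.
\end{itemize}
If $k=0$, we take $\Psi$ to be the identity. Put $W=\Psi^{-1}((R+1)\B)$, and note that $K\subset\Psi^{-1}(R\B)$.

By (III), the curve $Z\cap W^+$ is smooth and disjoint from $L$. Every Jordan curve in it bounds a disc in one of the simply connected pieces, and that disc lies in $W^+$ by the maximum principle for $|\Psi|^2$. So each component of $Z\cap W^+$ is a disc.

\smallskip
\noindent{\em Step 3: A second line.}
We claim that there are global coordinates $(v,u)$ on $\C^2$ in which $f(\zeta)=(\zeta,0)$, such that $|u|<c$ on $K$, the line $L^*=\{u=c\}$ meets $W$, and
\begin{equation}\label{eq:link}
H_1(U)\to H_1(W\setminus L^*)\quad\text{is injective.}
\end{equation}
If $k=0$, take $(v,u)=(z,w)$. Assume that $k\ge1$.

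Only finitely many components of $Z\cap W^+$ meet $\overline W$. Taking a large closed subdisc in each and thickening it, we get embeddings $h_j\colon\overline\D{}^2\to W^+\setminus(K\cup L)$ with disjoint images such that
\[
h_j^{-1}(Z)=\overline\D\times\{0\},\qquad Z\cap\overline W\subset\bigcup_jh_j(\D\times\{0\}),\qquad h_j(b\D\times\overline\D)\cap\overline W=\varnothing.
\]
The union of the discs $h_j(\overline\D\times\{0\})$ is holomorphically convex in $Z\cap W^+$, hence polynomially convex. Its union with $K$ is polynomially convex as well, because there is a polynomial that vanishes on $Z$ and is close to $1$ on $K$. By \eqref{eq:convex}, the hypotheses of Lemma \ref{lem:move} hold if the thickening is small enough.

Let $\Theta=(v,u)$ be given by that lemma. After an affine change of $v$ we have $v=z$ on $L=\{u=0\}$. If the approximation is close, then $|u|<c$ on $K$, and $h_j^{-1}(L^*)$ is the graph of a holomorphic function $y_j\colon\overline\D\to\D$. The sets
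\[
Z_j^t=W\cap h_j(\{y=t\,y_j(x)\}),\qquad 0\le t\le1,
\]
are closed complex curves in $W$ which avoid $K$. Hence $\lk(\sigma,Z_j^0)=\lk(\sigma,Z_j^1)$ for every cycle $\sigma$ in $U$. Each $Z_j^1$ is a union of components of $L^*\cap W$. So if $\sigma$ is zero in $H_1(W\setminus L^*)$, all these linking numbers vanish. The divisor of $g_l$ in $W$ is an integral combination of the $Z_j^0$, so every $g_l$ has winding number zero on $\sigma$. Thus $\sigma=0$ in $H_1(U)$. This proves \eqref{eq:link}, which also forces $L^*\cap W\ne\varnothing$.

\smallskip
\noindent{\em Step 4: Extending the bundle to the complement of both lines.}
Put $Y=W\setminus(L\cup L^*)$. The components of $(L\cup L^*)\cap W$ are simply connected by the maximum principle. By the Thom--Gysin sequence, $H_2(Y)=0$, and the meridians of these components form a basis of $H_1(Y)$.

The real analytic function $h=-\varphi|w|^2$ has finitely many critical values on $K$, and it maps $U\setminus L$ properly to $(0,\infty)$. So for small $\tau>0$ the smoothly bounded compact set
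\[
X=\{h\ge\tau\}=\{\varphi+\tau|w|^{-2}\le0\}
\]
is a deformation retract of $U\setminus L$. Consider on $Y$ the function
\[
\psi=\varphi+\frac{\tau}{|w|^2}+\chi\left(\frac1{|u-c|^2}+\frac1{(R+1)^2-|\Psi|^2}\right),
\]
where $\chi\ge0$ is smooth, convex, nondecreasing and unbounded, and the last term vanishes near $K$. Then $\psi$ is a strongly plurisubharmonic exhaustion of $Y$ with the regular sublevel set $\{\psi\le0\}=X$. By Morse theory, $Y$ is obtained from $X$, up to homotopy, by attaching cells of dimension at most two.

Let $m_0$ be a meridian of the component of $L\cap W$ which contains $U\cap L$. Let $m_1,m_2,\ldots$ be meridians of the other components of $L\cap W$. Let $X'$ be the disjoint union of $X$ and the circles $m_j$, $j\ge1$. We check that $H_1(X')\to H_1(Y)$ is injective. Suppose that $\sigma+\sum_{j\ge1}a_jm_j$ is zero in $H_1(Y)$, where $\sigma\in H_1(X)=H_1(U\setminus L)$. The $m_j$ bound in $W\setminus L^*$, so $\sigma$ is zero in $H_1(U)$ by \eqref{eq:link}. Since $U\cap L$ is connected, $\sigma$ is a multiple of $m_0$. The meridians being independent in $H_1(Y)$, all coefficients vanish.

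As $H_2(Y)=0$, it follows that
\begin{equation}\label{eq:H2}
H_2(Y,X)=0\quad\text{and}\quad H_2(Y,X')=0.
\end{equation}
In the second pair, $Y$ is understood to include the mapping cylinders of the $m_j$; this adds one $1$-cell and one $2$-cell for each $j\ge1$. Apply Lemma \ref{lem:GR} to the flat bundle on $X'$ which equals $E$ on $X$ and has holonomy $\mu$ on each circle. We obtain an extension of $E$ from $U\setminus L$ to $Y$ whose holonomy along every meridian of $L$ lies in $\Cc$. Nothing is claimed about the meridians of $L^*$.

\smallskip
\noindent{\em Step 5: Parallel copies and merging.}
Choose $R_i\in(R,R+1)$ such that $W'=\Psi^{-1}(R_i\B)$ meets $L^*$ and $bW'$ is transverse to $L\cup L^*$. For small $\kappa>0$ the tube $T^*=\overline{W'}\cap\{|u-c|\le\kappa\}$ misses $K\cup L$. Each of its components is a product of two closed discs, with $u-c$ as the second projection.

Fix $N\ge2N_0$ and distinct points $c_1,\ldots,c_N$ in the disc $\{|u-c|<\kappa\}$. On each component of $T^*$, use \eqref{eq:N} to write the holonomy of $E$ along the circle $|u-c|=\kappa$ as a product $\nu_1\cdots\nu_N$ of elements of $\Cc$. There is a flat bundle on the disc punctured at $c_1,\ldots,c_N$ with holonomies $\nu_1,\ldots,\nu_N$. We replace $E$ on the component in question by the pullback of this bundle. On one component we compute holonomies in a frame transported from $p$, and we choose the factors so that $\nu_1\cdots\nu_{N_0}=\gamma_i$. Put
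\[
P(u)=u(u-c_1)\cdots(u-c_N).
\]
We now have an admissible bundle on $\overline{W'}\setminus\{P(u)=0\}$ which equals $E$ over $O'$ and whose holonomy group at $p$ contains $\gamma_i$.

For $\delta>0$ consider the curve $L^\delta=\{P(u)=\delta v\}$. It is a graph over the $u$-axis, so it is the image of the straightenable embedding
\[
f^\delta(\zeta)=\left(\delta^{-1}P\Big(\frac{\delta\zeta}{P'(0)}\Big),\ \frac{\delta\zeta}{P'(0)}\right),
\]
written in the coordinates $(v,u)$. Clearly $f^\delta\to f$ uniformly on compacts as $\delta\to0$. Moreover, for small $\delta$,
\begin{equation}\label{eq:tail}
f^\delta(\zeta)\notin B'\quad\text{for }|\zeta|\ge r.
\end{equation}
Indeed, suppose that $f^\delta(\zeta_\delta)\in B'$ and $|\zeta_\delta|\ge r$ along a sequence $\delta\to0$. At these points $v$ is bounded, so $P(u)\to0$. Since $u$ omits the values $c_l$ on $B'$, we get $u\to0$, and hence $v/\zeta_\delta\to1$. So the $\zeta_\delta$ are bounded, and any limit point contradicts \eqref{eq:B'}.

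The curve $\{P(u)=0\}$ is smooth and transverse to $bW'$. For small $\delta$ there is therefore an isotopy of $\overline{W'}$, supported away from $\overline{O'}$, which carries its part in $\overline{W'}$ to $L^\delta\cap\overline{W'}$. This gives an admissible bundle on $W'\setminus L^\delta$ which equals $E$ over $O'$.

Fix such a small $\delta$ and set $f_i=\Psi\circ f^\delta$. Conditions (i) and (ii) follow from (I), from \eqref{eq:tail}, and from the inclusion $f(r\overline\D)\subset U$. Pushing the bundle forward by $\Psi$, we get an admissible bundle on $R_i\B\setminus L_i$. By (II), the line $L_i$ misses $\overline O$, and parallel transport along the segments identifies this bundle with $E$ over $O$. Let $\rho_i$ be its holonomy in the resulting frame at $p$. Then $\rho_i=\rho$ on loops in $O$, and $\gamma_i$ is in the image of $\rho_i$.

Since $R_i\B\setminus L_i$ is connected, we can choose $O_i$ satisfying (iii) and (iv). We then choose $B_i$, $r_i$, and $\epsilon_i$, in this order, to satisfy (c), (d), and (v). The induction is complete, and Theorem \ref{th:main} is proved.

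\begin{proof}[Proof of Corollary \ref{cor:main}]
Apply Theorem \ref{th:main} with $G=\SU(2)$. Let $\Gamma$ be generated by a free subgroup of rank two together with all diagonal matrices of finite order. Preimages of the two free generators generate a free subgroup of $\Pi=\pi_1(\C^2\setminus f(\C))$. In particular $\Pi\not\cong\Z$, so $f$ is knotted. If $\Pi$ were finitely generated, then the linear group $\rho(\Pi)$ would be residually finite by Malcev's theorem \cite{Malcev}. This is impossible, since $\rho(\Pi)$ contains the divisible group $\Q/\Z$.
\end{proof}

\section{Proof of Theorem \ref{th:many} and Corollary \ref{cor:many}}

We regard $\SU(2)$ as the group of unit quaternions, and we denote by $\Cc_\theta$ the conjugacy class of $e^{\mathrm i\theta}$, $0<\theta<\pi$. Let $\Pi$ be a group normally generated by an element $m$, and let $g\in\Pi$ be a commutator. Define
\[
d_{\Pi,m,g}(\theta)=\sup\big\{|\rho(g)-1|:\ \rho\colon\Pi\to\SU(2)\text{ a homomorphism},\ \rho(m)\in\Cc_\theta\big\}.
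\]
We shall distinguish groups by the rate of decay of these functions. First we show that
\begin{equation}\label{eq:flat}
d_{\Pi,m,g}(\theta)=O(\theta^n)\quad\text{as $\theta\to0$, for every $n$.}
\end{equation}
After a conjugation we may assume that $\rho(m)=\mu:=e^{\mathrm i\theta}$. We claim that for every $x\in\Pi$ and $n\ge0$ there are $l\in\Z$ and $C>0$, independent of $\theta$ and $\rho$, with $|\rho(x)-\mu^l|\le C\theta^n$. This is trivial for $n=0$. If it holds for $n$, then
\[
|\rho(xmx^{-1})-\mu|=\big|(\rho(x)-\mu^l)(\mu-1)-(\mu-1)(\rho(x)-\mu^l)\big|\le2C\theta^{n+1}.
\]
Every element of $\Pi$ is a product of conjugates of $m^{\pm1}$, so the claim holds for $n+1$. Since powers of $\mu$ commute, \eqref{eq:flat} follows.

Suppose that, up to isomorphism, only countably many groups are groups of lines. These groups are countable, so they give rise to only countably many functions $d_{\Pi,m,g}$. List these as $d_1,d_2,\ldots$. We will construct a line for which one of the functions is not in the list.

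Let $\mathbb F=\Q(t)$ be the field of rational functions. Given a line $L$ and a ball $R\B$, an {\em affine representation} is a homomorphism from $\pi_1(R\B\setminus L,p)$ to the affine group of $\mathbb F$ of the form
\[
\sigma\longmapsto\big(a\mapsto t^{\lk(\sigma,L)}a+\xi(\sigma)\big).
\]

We start with the straightenable line $L_0=\{z_2^2-1/4=\delta z_1\}$, where $(z_1,z_2)$ are the standard coordinates. For small $\delta>0$, the group $\pi_1(\B\setminus L_0,p)$ is freely generated by two meridians $x,y$. Put $g=[x,y]$, and choose $O_0$ to contain loops representing $x$ and $y$. Sending $x$ to $a\mapsto ta$ and $y$ to $a\mapsto ta+1$ defines an affine representation with $\xi(g)\ne0$.

We run the induction of Section \ref{sec:proof}, omitting the elements $\gamma_i$, with two additions. The first is that the geometric choices in Steps 1--5 depend on the representation only through a lower bound for $N$. Hence a single step can be applied to finitely many representations in $\SU(2)$ at once, each admissible for its own class $\Cc_\theta$.

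The second is that the same step also carries an affine representation along, without changing it on loops in $O$. We check this for a fixed $N$.
\begin{itemize}
\item In Step 1, any affine map with linear part $t$ is conjugate to $a\mapsto ta$ by a translation. We glue by these translations, so the linear part remains $t^{\lk(\cdot,L)}$.
\item In Step 4, prescribe on $Y$ the linear part $t^{\lk(\cdot,L)+N\lk(\cdot,L^*)}$. It agrees with the given one on $X$, because $|u|<c$ on $K$. The unknowns are the translation parts along the new $1$-cells, and each $2$-cell imposes a linear equation over $\mathbb F$. The coefficient matrix has entries in $\Z[t^{\pm1}]$, and at $t=1$ it becomes the matrix of $C_2(Y,X)\to C_1(Y,X)$. By \eqref{eq:H2} its rows are linearly independent over $\mathbb F$, so the system is solvable.
\item In Step 5, an affine map with linear part $t^N$ is the $N$-th power of the affine map with linear part $t$ and the same fixed point. We take this map for each $\nu_l$.
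\end{itemize}
Thus, for every $i$, the group $\Pi_i=\pi_1(R_i\B\setminus L_i,p)$ has an affine representation with $\xi(g)\ne0$. We deduce that there are a number $\theta_i\in(0,\pi)$ and a representation $\rho^{i}\colon\Pi_i\to\SU(2)$, admissible for $\Cc_{\theta_i}$, such that
\begin{equation}\label{eq:beat}
|\rho^{i}(g)-1|>d_i(\theta_i).
\end{equation}

Repeat the construction of $X$ in Step 4 with $\varphi=|\cdot|^2-R_i^2$ and with $L_i$ in place of $L$. It shows that $R_i\B\setminus L_i$ deformation retracts onto a compact strongly pseudoconvex domain, so it has the homotopy type of a finite $2$-complex. Its second homology vanishes, and its first homology has a basis of meridians $m_1,\ldots,m_q$, one for each component of $L_i\cap R_i\B$. Hence $\Pi_i$ has a presentation with $n+q$ generators and $n$ relators, in which the relators together with words for $m_1,\ldots,m_q$ have a nonsingular matrix of exponent sums. These $n+q$ words define a real analytic self-map of $\SU(2)^{n+q}$ which is a local diffeomorphism at the identity.

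Consequently, near the trivial representation the relators cut out the space of representations $\Pi_i\to\SU(2)$ transversely, and the images of $m_1,\ldots,m_q$ are real analytic coordinates on it. For $|\theta|<\theta_*$, with $\theta_*>0$ small, and for any tuple $\mathbf e=(e_1,\ldots,e_q)$ of imaginary unit quaternions, let $\rho_{\theta,\mathbf e}$ be the representation with coordinates $\exp(\theta e_1),\ldots,\exp(\theta e_q)$. For $\theta>0$ it is admissible for $\Cc_\theta$. For $\mathbf e_0=(\mathrm i,\ldots,\mathrm i)$ it is the abelian representation $\sigma\mapsto e^{\mathrm i\theta\,\lk(\sigma,L_i)}$.

Choose $\theta\in(0,\theta_*)$ such that $e^{2\mathrm i\theta}$ is transcendental, and embed $\mathbb F$ in $\C$ by $t\mapsto e^{2\mathrm i\theta}$. Conjugation by $e^{\mathrm i\theta}$ acts on the plane of quaternions $\C\,\mathrm j$ as multiplication by $t$. Therefore $\sigma\mapsto\xi(\sigma)\,\mathrm j$ is a cocycle for the adjoint action of $\rho_{\theta,\mathbf e_0}$, that is, a tangent vector to the space of representations at this point. Its components at $m_1,\ldots,m_q$ lie in $\C\,\mathrm j$, so they are tangent to $\Cc_\theta$. It is therefore the derivative of $\rho_{\theta,\mathbf e}$ along some variation of $\mathbf e$.

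Since $\xi(g)\ne0$, there is an $\mathbf e$ with $\rho_{\theta,\mathbf e}(g)\ne1$. Fix this $\mathbf e$. The real analytic function $\theta\mapsto\rho_{\theta,\mathbf e}(g)-1$ is not identically zero, so it vanishes only to finite order at $\theta=0$. In view of \eqref{eq:flat}, inequality \eqref{eq:beat} holds for $\rho^i=\rho_{\theta_i,\mathbf e}$ with $\theta_i>0$ small.

After the $i$-th step of the induction we add $\rho^i$ to the finite set of representations which are carried along. Let $\Pi$ be the group of the limit line, and let $m\in\Pi$ be a meridian. For every $i$ we obtain a representation $\Pi\to\SU(2)$ which maps $m$ into $\Cc_{\theta_i}$ and agrees with $\rho^i$ on the loop $g$ in $O_0$. By \eqref{eq:beat},
\[
d_{\Pi,m,g}(\theta_i)>d_i(\theta_i)\quad\text{for every }i.
\]
So $d_{\Pi,m,g}$ is not in the list. This contradiction proves Theorem \ref{th:many}.

\begin{proof}[Proof of Corollary \ref{cor:many}]
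If $L\subset\C^2$ is a line, then $L\times\C^{n-2}$ is a properly embedded copy of $\C^{n-1}$ in $\C^n$. Its complement is $(\C^2\setminus L)\times\C^{n-2}$, whose fundamental group is the group of $L$. The result follows from Theorem \ref{th:many}.
\end{proof}

\end{document}
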